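\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\SD}{\mathrm{SD}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\SI}{SI}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ord}{ord}

\title[Strange duality on the projective plane]{The orthogonal transpose and Le Potier's strange duality for one--dimensional sheaves on the projective plane}
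\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Le Potier's strange duality map is an isomorphism for every pair of orthogonal classes of semistable sheaves on the projective plane in which one class has positive rank and the other is one--dimensional. There is no restriction on the rank, the Chern classes or the degree. Our treatment of the duality resembles the way Azenhas, Conflitti and Mamede handle the hidden conjugation symmetry of Littlewood--Richardson coefficients: after composition with an orthogonal transpose, a single map remains to be understood. Here that map is a restriction of semi--invariants, and it is bijective in large degree. To descend to every degree we add string sheaves supported on a triangle, and prove that the resulting direct sums fill log canonical centers of moduli spaces of Bridgeland semistable objects.
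\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to prove Le Potier's strange duality conjecture in the form recorded by Danila \cite{Dan}, that is, between sheaves of positive rank and one--dimensional sheaves on the complex projective plane $\PP$. Strange duality is a geometric relative of the conjugation symmetry of Littlewood--Richardson (LR) coefficients, which is analyzed in \cite{ACM}.

\subsection{Theta functions and strange duality}
Let $c\in K(\PP)$ be the class of a Gieseker semistable sheaf of rank $r>0$, and let $u$ be the class of a pure one--dimensional sheaf of degree $d>0$ with $\chi(c\cdot u)=0$. Let $M(c)$ and $M(u)$ be the moduli spaces of semistable sheaves. The first carries a line bundle $\Theta_u$ with fibre $\det R\Gamma(E\otimes u)^{-1}$ at $E$, and the second carries the analogous line bundle $\Theta_c$.

If $E$ is torsion free and $F$ is pure of dimension one, then $\mathcal Tor_i(E,F)=0$ for $i>0$ and $H^2(E\otimes F)=0$. In families, $R\Gamma(E\otimes F)$ is therefore locally a square matrix. Its determinant is a section
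$$\theta\in H^0(M(c),\Theta_u)\otimes H^0(M(u),\Theta_c),$$
and $\theta(E,F)\ne0$ exactly when $H^*(E\otimes F)=0$. This section defines the \emph{strange duality map}
$$\SD: H^0(M(u),\Theta_c)^*\longrightarrow H^0(M(c),\Theta_u),$$
which sends evaluation at $F$ to the \emph{theta function} $\theta_F=\theta(\,\cdot\,,F)$. Le Potier conjectured the following statement.

\begin{theorem}\label{main}
For all $c$ and $u$ as above, $\SD$ is an isomorphism. Equivalently, both spaces of sections are spanned by theta functions.
\end{theorem}

Strange duality on curves is a theorem of Belkale \cite{Bel08} and Marian--Oprea \cite{MO}. On the plane, most of the work concerns the family $c_1(c)=0$, $c_2(c)=n$, $\chi(u)=0$. Rank one is elementary, see \cite{Yuan12}. Danila \cite{Dan} proved the conjecture for $r=2$, $n\le19$, $d\le3$. Further rank two cases are due to Abe \cite{Abe10} and G\"ottsche--Yuan \cite{GY}.

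The closest result known to us is Yuan's \cite{Yuan21}. In that family, $\SD$ is always injective, and it is bijective if $r=n$, $r=n-1$ or $d\le3$. Yuan uses the Derksen--Weyman theorem \cite{DW} for $r=n$ and then lowers the rank by restricting sections. The use of \cite{DW} for moduli spaces of height zero goes back to Abe \cite{Abe15}. Theorem \ref{main} gives surjectivity in the whole family, and both injectivity and surjectivity for every other slope. The version of the conjecture in which both classes have positive rank, studied for instance in \cite{BGJ}, is not addressed here.

\subsection{The orthogonal transpose and the remaining map}
The identity $c_{\kappa\,\nu\,\lambda}=c_{\kappa^t\,\nu^t\,\lambda^t}$ is hidden in the usual models of LR coefficients. The identity $c_{\kappa\,\nu\,\lambda}=c_{\lambda^t\,\nu^t\,\kappa^t}$ is exhibited by a simple map, the \emph{orthogonal transpose} $\blacklozenge$, which complements shapes in a rectangle and transposes them. Azenhas, Conflitti and Mamede \cite{ACM} compose the hidden symmetry $\varrho$ with $\blacklozenge$, so that all of the difficulty lies in the one map $\rho=\varrho\blacklozenge$.

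Our proof has a similar division of the problem. The linear form of the orthogonal transpose is the reciprocity of Derksen and Weyman for semi--invariants of quivers (Remark \ref{re:LR}). We show that it passes to the Beilinson quiver with its relations. This gives a graded ring of semi--invariants $S$ and, for $u$ equal to $k$ times a primitive class, a factorization
\begin{equation}\label{factor}
\rho:\ S_k\overset{\blacklozenge}{\longrightarrow}H^0(M(u),\Theta_c)^*\overset{\SD}{\longrightarrow}H^0(M(c),\Theta_u).
\end{equation}
Here $\blacklozenge$ is surjective and $\rho$ is restriction to the locus of semistable sheaves. The map $\rho$ is bijective for large $k$, hence so is $\SD$.

The orthogonal transpose turns multiplication by a theta function $\theta_G$ into the dual of restriction along $F\mapsto F\oplus G$. Lowering $k$ thus becomes a problem of extending sections from a locus of direct sums. We solve it for two explicit sheaves $G$ on the coordinate triangle. Their loci turn out to be log canonical centers, to which the vanishing theorem of Ambro and Fujino applies.

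\subsection{Organization}
Section \ref{s:prelim}, in three subsections, fixes notation and states the published results that we use. Section \ref{s:strings} constructs the sheaves $G$. Section \ref{s:transpose} defines the maps in \eqref{factor} and proves Theorem \ref{main} in large degree. Section \ref{s:model} describes the birational model of $M(u)$ on which $\Theta_c$ is ample. In Section \ref{s:lc} we find the log canonical centers and descend to every degree. Rank one, and the classes whose discriminant is minimal for their slope, are treated directly in Appendix \ref{a:extremal}.

\section{Preliminaries on sheaves, quivers and log canonical centers}\label{s:prelim}

\subsection{Classes and moduli stacks}\label{ss:classes}
Let $\mu$ be the slope of $c$ and $\Delta=\frac12\mu^2-\ch_2(c)/r$ its discriminant. Twisting $c$ and $u$ by opposite line bundles, we assume $|\mu|\le\frac12$. Write $\mu=a/e$ in lowest terms, with $e>0$. The one--dimensional classes orthogonal to $c$ are the classes $u_k=ku_1$ of degree $d=ke$ and Euler characteristic $-ka$. Put $h(x)=\frac12(x+1)(x+2)$. Riemann--Roch gives
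\begin{equation}\label{RR}
\chi(v\cdot u_k)=d\,(c_1(v)-\mu\rk v),\qquad
\chi(c\cdot v)=r\rk v\,\big(h(\mu+\mu(v))-\Delta-\Delta(v)\big),
\end{equation}
the second formula for $\rk v\neq 0$. The Euler form $\chi(\,\cdot\,,\cdot\,)=\sum(-1)^i\dim\Ext^i$ equals $-d'd''$ on one--dimensional sheaves of degrees $d'$ and $d''$.

Let $\fM$ and $\fN_k$ be the stacks of semistable sheaves of classes $c$ and $u_k$. Set
$$B_k=H^0(\fM,\Theta_{u_k}),\qquad V_k=H^0(\fN_k,\Theta_c),\qquad \SD_k:V_k^*\to B_k .$$
These are also the spaces of sections on the coarse spaces, and $V_0=B_0=\CC$.

The stack $\fN_k$ is smooth and irreducible of dimension $d^2$, and $M(u_k)=|\OO(d)|$ for $d\le2$ \cite{LP93}. The stack of slope semistable torsion free sheaves of class $c$ is smooth and irreducible, and its general member is locally free if $r\ge2$ \cite{HL}.

We recall the classification of Dr\'ezet and Le Potier \cite{DLP,LP97}. To $\mu$ is attached an exceptional bundle $E_\gamma$ of slope $\gamma$, and a rational number
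$$\delta(\mu)=h(-|\mu-\gamma|)-\Delta(E_\gamma)>\tfrac12 .$$
A class of slope $\mu$ contains a semistable sheaf in exactly two cases. Either its discriminant is at least $\delta(\mu)$, and then it contains a stable sheaf. Or it is a multiple of $[E_\gamma]$, and then its only semistable sheaf is a sum of copies of $E_\gamma$, of discriminant less than $\frac12$.

\begin{definition}
The class $c$ is \emph{extremal} if it is a multiple of $[E_\gamma]$, or if $\mu\ne\gamma$ and $\Delta=\delta(\mu)$.
\end{definition}

If $c$ is not extremal, then $\Delta>\frac12$, and there are semistable bundles of slope $\mu$ with smaller discriminant and with larger discriminant.

\begin{lemma}\label{unstable}
Consider a flat family of pure sheaves of class $u_k$ over a smooth base, with surjective Kodaira--Spencer maps. The sheaves which are not stable occur in codimension at least $d-1$.
\end{lemma}

\begin{proof}
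Such a sheaf has a filtration with semistable quotients $F_1,\dots,F_l$, $l\ge2$, of weakly decreasing slopes and of degrees $d_1,\dots,d_l$. For $i\le j$ we have $\Ext^2(F_j,F_i)=\Hom(F_i,F_j(-3))^*=0$. So these filtered sheaves form a stack of dimension $\sum_{i\le j}d_id_j\le d^2-(d-1)$. The base maps smoothly to the stack of all sheaves of class $u_k$, whose dimension is everywhere at least $d^2$.
\end{proof}

\subsection{Presentations and semi--invariants of quivers}
Let $Q$ be a quiver without oriented cycles. Let $\mathbf n$ be a dimension vector with all $n_i>0$, and $w$ an integer vector with $\sum w_in_i=0$. Denote by $\SI(Q,\mathbf n)_w$ the space of polynomials on $\Rep(Q,\mathbf n)$ of weight $\prod\det_i^{w_i}$ under $GL_{\mathbf n}=\prod GL_{n_i}$.

A \emph{format} of weight $w$ consists of two lists of vertices, labelling rows and columns, such that the number of rows labelled $i$ minus the number of columns labelled $i$ is $w_i$. It is \emph{minimal} if no vertex is in both lists. A \emph{presentation} is a matrix $\phi$ whose entry in a column labelled $i$ and a row labelled $j$ is a linear combination of paths from $i$ to $j$. Evaluating the paths in $X\in\Rep(Q,\mathbf n)$ gives a square matrix, and we put
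$$\theta_\phi(X)=\det X(\phi).$$
Invertible row and column operations over the path algebra multiply $\theta_\phi(X)$ by a character which depends only on $\mathbf n$. A polynomial in $\phi$ with this character is called an \emph{$\mathbf n$--semi--invariant}.

\begin{theorem}[Derksen--Weyman]\label{DW}
$(a)$ In any format of weight $w$, the functions $\theta_\phi$ span $\SI(Q,\mathbf n)_w$.

$(b)$ Suppose that $\SI(Q,\mathbf n)_w\ne0$. In every sufficiently large format, the functions $\phi\mapsto\theta_\phi(X)$ span the $\mathbf n$--semi--invariants.
\end{theorem}

This is \cite[Theorem 1 and Corollary 1]{DW} in the language of presentations. Indeed, when $\SI(Q,\mathbf n)_w\neq0$, the weight $w$ is that of the canonical projective resolutions $\phi_Y$ of the representations $Y$ of some dimension vector. By \cite{DW}, $\det X(\phi_Y)$ is a perfect pairing between the corresponding spaces of semi--invariants in $X$ and in $Y$. In a large format, a general presentation is equivalent to some $\phi_Y\oplus\mathrm{id}$, which gives $(b)$. In any format, a general presentation is equivalent to $\phi_0\oplus\mathrm{id}$ with $\phi_0$ in the minimal format, which gives $(a)$.

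\begin{remark}\label{re:LR}
Under the Cauchy decomposition, this pairing matches the partition $\lambda$ on an arrow of $X$ with the transposed complement $\lambda^{\vee t}$ on the same arrow of $Y$. For the triple flag quiver it pairs spaces of dimensions $c_{\kappa\,\nu\,\lambda}$ and $c_{\lambda^t\,\nu^t\,\kappa^t}$; see also \cite{Bel04}. In this sense it is the linear form of the map $\blacklozenge$ of \cite{ACM}.
\end{remark}

\subsection{Log canonical centers}
A nonzero rational top form $\omega$ on a variety has \emph{logarithmic poles} if $\ord_v\omega\ge-1$ for every divisorial valuation $v$. In a finite extension of function fields, $\ord_v\omega+1$ is multiplied by the ramification index. So the property may be checked after a generically finite pullback. The invariant form on a torus has it.

Suppose that $Z$ is a normal projective variety, and that $\omega$ has logarithmic poles and vanishes along no prime divisor of $Z$. Then $D=-\operatorname{div}\omega$ is effective, $K_Z+D=0$, and $(Z,D)$ is log canonical. Its \emph{log canonical (lc) centers} are the centers on $Z$ of the valuations with $\ord_v\omega=-1$.

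\begin{theorem}[Ambro, Fujino]\label{AF}
In this situation, let $W$ be a union of lc centers, with its reduced structure. Then $W$ is seminormal, and $H^0(Z,L)\to H^0(W,L)$ is surjective for every ample line bundle $L$.
\end{theorem}

See \cite[Theorem 4.4 and Proposition 4.7]{Amb} and \cite{Fuj}. We use seminormality as follows. If $\widetilde W\to W$ is finite and surjective and $\widetilde W$ is reduced, then a section of $L$ on $\widetilde W$ which is constant on fibres comes from $W$.

\section{String sheaves on the coordinate triangle}\label{s:strings}

Let $T\subset\PP$ be the coordinate triangle, with vertices $p_j$, $j\in\mathbb Z/3$. Let $\Gamma=\Gamma_1\cup\dots\cup\Gamma_e$ be a chain of $e$ projective lines. Mark distinct points $q_0,\dots,q_e$ with $q_{j-1},q_j\in\Gamma_j$, so that $q_1,\dots,q_{e-1}$ are the nodes. Choose $\pi:\Gamma\to T$ with $\pi(q_j)=p_j$, mapping each $\Gamma_j$ isomorphically onto a side. Let $\mathcal L$ be the line bundle on $\Gamma$ with
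$$\deg\mathcal L|_{\Gamma_1\cup\dots\cup\Gamma_j}=-\lfloor j\mu\rfloor-1,\qquad 1\le j\le e.$$

\begin{definition}
Put $G=\pi_*\mathcal L$, and let $G'$ be its image under the cyclic permutation of the coordinates.
\end{definition}

These are string sheaves in the sense of the classification of Drozd and Greuel \cite{DG}. Both have class $u_1$.
\begin{equation}\label{counts}
\begin{gathered}
\text{The ranks of $G$ along the three sides add up to $e$.}\\
\text{The dimensions of the fibres of $G$ at the three vertices add up to $e+1$.}
\end{gathered}
\end{equation}
Since $3$ cannot divide both sums, $G\not\cong G'$.

\begin{example}
If $\mu=0$, then $G=\OO_\ell(-1)$ for a side $\ell$. If $\mu=\frac12$, then $G$ is the restriction of $\OO(-1)$ to the union of two sides.
\end{example}

\begin{proposition}\label{strings}
Let $E$ be a general semistable sheaf in any class of slope $\mu$ and rank at least two. Then $H^*(E\otimes G)=H^*(E\otimes G')=0$.
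\end{proposition}

\begin{proof}
By symmetry we only consider $G$. We first construct one bundle $\mathcal E$ on $T$, of rank $e$ and of degree $a$ on each side, with $H^*(\mathcal E\otimes G)=0$. On each side take $\bigoplus_{\tau=0}^{e-1}\OO(\lfloor(\tau+a)/e\rfloor)$. At each vertex glue the summand $\tau$ of the incoming side to the summand $\tau+a$, taken modulo $e$, of the outgoing side.

Then $\pi^*\mathcal E\otimes\mathcal L$ is a sum of line bundles indexed by $\tau$, whose degrees on $\Gamma_1\cup\dots\cup\Gamma_j$ are
$$\kappa_j=\lfloor(\tau+ja)/e\rfloor-\lfloor ja/e\rfloor-1\in\{-1,0\},\qquad \kappa_e=-1 .$$
Put $\kappa_0=0$. Suppose that one of these line bundles has a nonzero section. Take a maximal subchain $\Gamma_i\cup\dots\cup\Gamma_j$ on no component of which the section is zero. The section vanishes at $q_{i-1}$ if $i>1$, and at $q_j$ if $j<e$. So the degree $\kappa_j-\kappa_{i-1}$ of the subchain is at least $[i>1]+[j<e]$, where brackets denote truth values. But $\kappa_j\le[j<e]-1$ and $-\kappa_{i-1}\le[i>1]$. Hence $H^0=0$, and $H^1=0$ because $\chi=\kappa_e+1=0$.

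Replacing a sum of copies of $E_\gamma$ by $E_\gamma$, we may now assume that $E$ is a stable bundle. The cokernel of $H^1(\PP,\mathcal End_0E)\to H^1(T,\mathcal End_0E)$ embeds in $H^2(\mathcal End_0E(-3))=H^0(\mathcal End_0E)^*=0$. So the bundles $E|_T\otimes\xi$, with $E$ varying and $\xi\in\operatorname{Pic}^0T$, fill an open subset of the stack of bundles on $T$ of their rank and multidegree. That stack is irreducible, and it contains a sum of copies of $\mathcal E$. Hence $H^*(E\otimes\xi\otimes G)=0$ for general $E$ and $\xi$. Finally $\xi\otimes G\cong G$, because $\pi^*\xi$ is trivial.
\end{proof}

In particular $\theta(E,G^{\oplus k})\ne0$, so $\theta\neq0$ for every $k$. Moreover, a pure sheaf $F$ with $H^*(E\otimes F)=0$ for some bundle $E$ is semistable, since a destabilizing subsheaf $F'$ would have $\chi(E\otimes F')>0$. As $u_1$ is primitive, $G$ and $G'$ are stable.

\section{The orthogonal transpose and strange duality in large degree}\label{s:transpose}

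\subsection{Sections as polynomials in a presentation}
Let $(P_1,P_2,P_3)$ be an exceptional triple of bundles. Such a triple is full and strong. Write $u_k=\sum w_i[P_i]$. A format of weight $w$ determines two sums $P^-$ and $P^+$ of these bundles, for the columns and the rows. Put $H=\Hom(P^-,P^+)$. For the \emph{standard triple} we have
$$(P_1,P_2,P_3)=(\OO(-2),\Omega_\PP,\OO(-1)),\qquad w=d\,(-1-\mu,\ \mu,\ 1-\mu).$$
It satisfies the hypothesis of the next lemma.

\begin{lemma}\label{extend}
Suppose that $\mathcal Hom(P_i,P_j)$ is globally generated whenever $w_i<0<w_j$.

$(a)$ In the minimal format, the maps which are not injective have codimension at least two in $H$. The general cokernel is a line bundle on a smooth curve.

$(b)$ Let $d\ge3$, and suppose that the triple is standard or that no $w_i$ is zero. Then, in any format, the maps outside a set of codimension two are injective with stable cokernel. Hence pullback embeds $V_k$ in the space of polynomials on $H$.
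\end{lemma}

\begin{proof}
$(a)$ For each $p\in\PP$, the polynomial $\phi\mapsto\det\phi(p)$ is irreducible, by global generation. A divisor of non--injective maps would be the zero set of each of these polynomials. For $\phi$ outside it, $\det\phi$ would be a nowhere vanishing section of $\OO(d)$, which is absurd. The second claim follows from Bertini's theorem, as corank two occurs in codimension four.

$(b)$ For each $i$, the map $\phi$ has a block of scalars from the copies of $P_i$ in $P^-$ to those in $P^+$. Where the three blocks have maximal rank, $\phi$ is equivalent to $\phi_0\oplus\mathrm{id}$ with $\phi_0$ minimal. By $(a)$, no divisor of non--injective maps meets this open set.

The $i$th block drops rank in codimension $|w_i|+1$. This can be a divisor only for the standard triple with $w=(-d,0,d)$. That divisor is irreducible, and it contains the injective map
$$\big(\OO(-2)^2\to\Omega_\PP\big)\oplus\big(\Omega_\PP\to\OO(-1)^2\big)\oplus\big(\OO(-2)\to\OO(-1)\big)^{d-2}\oplus\mathrm{id}$$
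with general summands. So non--injective maps have codimension at least two in all cases.

Since the triple is strong, the family of cokernels has surjective Kodaira--Spencer maps. It therefore dominates $\fN_k$, and Lemma \ref{unstable} applies to it. The bundle $\Theta_c$ is trivial on this family, and its sections extend to $H$ by Hartogs' theorem.
\end{proof}

\subsection{The orthogonal transpose $\blacklozenge$ on the Beilinson quiver}
In the rest of this section $r\ge2$, $\Delta>\frac12$, and the triple is standard. The algebra $\operatorname{End}(\bigoplus P_i)$ is the path algebra of the quiver $Q$ with three arrows $1\to2$ and three arrows $2\to3$, modulo six relations. By Beilinson's theorem, its modules $X$ are the complexes
\begin{equation}\label{monad}
E=\big[\,X_1\otimes\OO(-1)\to X_2\otimes\OO\to X_3\otimes\OO(1)\,\big]
\end{equation}
in degrees $-1,0,1$, where $R\Gamma(E\otimes P_i)=X_i[-1]$.

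A slope semistable sheaf $E$ of class $c$ has $H^0(E\otimes P_i)=H^2(E\otimes P_i)=0$, so it is of this form. Its dimension vector $\mathbf n$ is positive by \eqref{RR}. A presentation $\phi$ induces a map $\bar\phi\in H$. If $\bar\phi$ is injective with cokernel $F$, then $X(\phi)$ represents $R\Gamma(E\otimes F)$, and $\theta_\phi(X)=\theta(E,F)$.

Let $R\subset\Rep(Q,\mathbf n)$ be the \emph{scheme} defined by the relations, so that $\fM$ is open in $[R/GL_{\mathbf n}]$. Let $S_k$ be the space of semi--invariants on $R$ whose weight is that of $u_k$, and put $S=\bigoplus S_k$. Restriction to $\fM$ gives
$$\rho:S_k\to B_k .$$

\begin{proposition}\label{lozenge}
For $d\ge3$ there is a surjective linear map $\blacklozenge:S_k\to V_k^*$ with $\SD_k\circ\blacklozenge=\rho$.
\end{proposition}

\begin{proof}
Fix a large format and let $s\in V_k$. By Lemma \ref{extend}, $\phi\mapsto s(\bar\phi)$ is a polynomial. It is an $\mathbf n$--semi--invariant, by the definition of $\Theta_c$. Since $\theta\neq0$, Theorem \ref{DW} gives a unique linear form $\ell_s$ on $\SI(Q,\mathbf n)_w$ with
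$$\ell_s(\theta_\phi)=s(\bar\phi)\quad\text{for all }\phi .$$
We claim that $\ell_s$ kills the semi--invariants lying in the ideal of $R$.

Let $Q^+$ be $Q$ with one new arrow $1\to3$ for each relation. Take polynomials on $\Rep(Q^+,\mathbf n)$ which are linear in the new arrows, and substitute the relations for those arrows. This is an equivariant surjection onto the ideal of $R$. By complete reducibility it is also surjective on semi--invariants of weight $w$. Apply Theorem \ref{DW}$(a)$ to $Q^+$ and take the part linear in the new arrows. We find that the semi--invariants of weight $w$ in the ideal are spanned by the derivatives
$$\frac{d}{d\varepsilon}\Big|_{\varepsilon=0}\theta_{\phi+\varepsilon\psi},$$
where the entries of $\psi$ are relations. Since $\bar\psi=0$, the value $\ell_s(\theta_{\phi+\varepsilon\psi})=s(\bar\phi)$ does not depend on $\varepsilon$. This proves the claim.

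So $s\mapsto\ell_s$ is an injection $V_k\to S_k^*$. Its transpose $\blacklozenge$ is surjective, and it sends $\theta_\phi$, for general $\phi$, to evaluation at $\operatorname{coker}\bar\phi$. These $\theta_\phi$ span $S_k$, so $\SD_k\circ\blacklozenge=\rho$.
\end{proof}

\subsection{The remaining map $\rho$}
Let $R^{ss}\subset R$ be the open set where some element of $S$ of positive degree does not vanish.

\begin{lemma}\label{integral}
Every semistable sheaf of class $c$ lies in $R^{ss}$. Consequently $\bigoplus B_k$ is integral over $\rho(S)$, which is generated by theta functions.
\end{lemma}

\begin{proof}
By King's criterion \cite{King}, we must check that $\chi(E'\cdot u_k)\le0$ for every submodule $E'$ of $E$. Let $E''$ be the quotient. The sheaf $\mathcal H^{-1}(E')$ is zero. The sheaf $\mathcal H^0(E')$ is an extension of a subsheaf of $E$ by $\mathcal H^{-1}(E'')$, and the latter is a subsheaf of a sum of copies of $\OO(-1)$. The sheaf $\mathcal H^1(E')$ is a quotient of a sum of copies of $\OO(1)$. The inequality now follows from \eqref{RR}.

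Thus $\rho(S)$ has no base points on the projective variety $M(c)$, which gives integrality. The last claim follows from Theorem \ref{DW}$(a)$ and Lemma \ref{extend}$(a)$.
\end{proof}

\begin{lemma}\label{normal}
The scheme $R^{ss}$ is normal and irreducible.
\end{lemma}

\begin{proof}
Let $E\in R^{ss}$, with cohomology sheaves $\mathcal H^i$. By Theorem \ref{DW}$(a)$ and Lemma \ref{extend}$(a)$, there is a line bundle $F$ on a smooth curve $C$ with $R\Gamma(E\otimes F)=0$. Moving $F$ by $PGL_3$, we may assume that $C$ is in general position with respect to the $\mathcal H^i$. On a smooth curve a complex is the sum of its cohomology sheaves, so each $\mathcal H^i\otimes F$ is acyclic. It follows that $\mathcal H^i$ has no one--dimensional torsion, and that its torsion free quotient is zero or slope semistable of slope $\mu$.

By \eqref{monad} and $|\mu|<1$, this forces $\mathcal H^{-1}=0$, and $\mathcal T=\mathcal H^1$ to have finite length, say $j$. The kernel of the second map in \eqref{monad} is locally free. So $E_0=\mathcal H^0$ has projective dimension at most one, and hence no zero--dimensional torsion. Thus $E_0$ is torsion free and slope semistable.

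We count the dimension of the stratum with given $j$ in $[R^{ss}/GL_{\mathbf n}]$. Put $N=-\chi(c,c)$.
\begin{itemize}
\item The sheaves $\mathcal T$ form a stack of dimension $j$, because pairs of commuting $j\times j$ matrices form a variety of dimension $j^2+j$.
\item The sheaves $E_0$ form a stack of dimension $-\chi(E_0,E_0)=N-2rj$.
\item Given both, $E$ is a point of $[\Ext^2(\mathcal T,E_0)/\Ext^1(\mathcal T,E_0)]$, which has dimension $rj$.
\end{itemize}
So the stratum has dimension at most $N-(r-1)j$.

On the other hand, $R$ is defined by $6n_1n_3$ equations, and $N=\dim\Rep(Q,\mathbf n)-6n_1n_3-\dim GL_{\mathbf n}$. Hence $R^{ss}$ is a local complete intersection. Since $r\ge2$, the stratum $j=0$ is dense in it, and this stratum is irreducible.

The scheme $R$ is smooth wherever $\Ext^2(E,E)=\Hom(E,E(-3))^*$ vanishes. This holds for $j=0$. At a general point with $j=1$, the sheaf $E_0$ is locally free at the support of $\mathcal T$, and the class in $\Ext^2(\mathcal T,E_0)$ is nonzero. A map $E\to E(-3)$ is zero on $E_0$ by semistability. It is then zero on $\mathcal T$, because the class is nonzero. So it comes from $\Ext^1(\mathcal T,E_0(-3))=0$. Thus $R^{ss}$ is regular in codimension one, and Serre's criterion applies.
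\end{proof}

\begin{corollary}\label{large}
For all sufficiently large $k$, the maps $\rho$, $\blacklozenge$ and $\SD_k$ are bijective.
\end{corollary}

\begin{proof}
The kernel and cokernel of $S_k\to H^0(R^{ss},\Theta_{u_k})^{GL_{\mathbf n}}$ are the degree $k$ parts of $H^0_{S_+}(S)$ and $H^1_{S_+}(S)$. They vanish for large $k$, since $S$ is finitely generated. By Lemma \ref{normal}, restriction from $R^{ss}$ to $\fM$ is injective. It is also surjective. Indeed, an element of $B_k$ is a rational section on the normal variety $R^{ss}$, and it is integral over the regular sections by Lemma \ref{integral}. So $\rho$ is bijective, and Proposition \ref{lozenge} gives the rest.
\end{proof}

\section{The ample model of the theta bundle}\label{s:model}

In this section and the next, $r\ge2$ and $c$ is not extremal.

\subsection{Semistable objects on the wall defined by $c$}
We recall Bridgeland stability from \cite[Sections 5--8]{ABCH}. For $s\in\mathbb R$, let $\mathcal A_s$ be the abelian category of complexes with cohomology in degrees $-1$ and $0$ such that $\mathcal H^{-1}$ is torsion free with all slopes at most $s$, and all slopes of $\mathcal H^0$ exceed $s$. Put $\ch^s=e^{-s[\ell]}\ch$, where $\ell$ is a line. For $t>0$, stability at $(s,t)$ is defined on $\mathcal A_s$ by the slope $(\ch_2^s-\frac{t^2}2\ch_0)/\ch_1^s$.

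Put $s_0=-\mu-\frac32$ and $t_0=\sqrt{2\Delta+\frac14}$, so that $t_0>1$. The class $u_k$ has slope $s_0-s$, and its walls are semicircles centered at $s_0$. On the semicircle
\begin{equation}\label{wall}
(s-s_0)^2+t^2=t_0^2
\end{equation}
Riemann--Roch gives $\ch_2^s(v)-\frac{t^2}2\ch_0(v)-(s_0-s)\ch_1^s(v)=\chi(c\cdot v)/r$.

\begin{definition}
An object $F\in\mathcal A_{s_0}$ of class $u_k$ is \emph{$c$--semistable} if $\chi(c\cdot F')\le0$ for all subobjects $F'$. It is \emph{$c$--stable} if the inequality is strict for $0\ne F'\ne F$. Let $\fZ_k$ be the stack of $c$--semistable objects of class $u_k$.
\end{definition}

These are the objects of class $u_k$ which are semistable at one point of \eqref{wall}, equivalently at all of its points. Let $m$ be the integer with $m-1\le s_0-t_0<m$. Since $\chi(c(j))=\frac r2((j-s_0)^2-t_0^2)$, we have
\begin{equation}\label{signs}
\chi(c(m-2))>0,\qquad \chi(c(m-1))\ge0,\qquad \chi(c(m))<0 .
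\end{equation}
Near its left end, \eqref{wall} lies in the quiver region of $\langle\OO(m-2)[2],\OO(m-1)[1],\OO(m)\rangle$. By \cite[Sections 7 and 8]{ABCH}, $\fZ_k$ is therefore the stack of complexes
\begin{equation}\label{heart}
Y_1\otimes\OO(m-2)\to Y_2\otimes\OO(m-1)\to Y_3\otimes\OO(m),
\end{equation}
in degrees $-2,-1,0$, which are King semistable for the weight $\chi(c\,\cdot\,-)$. All three $Y_i$ are nonzero, by \eqref{RR}.

By \cite{King}, $\fZ_k$ has a projective good quotient $Z_k$, whose points are the direct sums of stable objects of equal slope. Their automorphisms act trivially on $\Theta_c$, which descends to an ample line bundle $L$ on $Z_k$. We let $Z_0$ be a point.

\begin{lemma}\label{stable}
The sheaves $G$ and $G'$, and the general member of $\fN_k$ for $k\ge1$, are $c$--stable.
\end{lemma}

\begin{proof}
Let $E$ be a semistable bundle of slope $\mu$, and let $X\in\mathcal A_{s_0}$. Comparing slopes gives $\Hom(E^*,\mathcal H^{-1}X)=0$ and $\Hom(\mathcal H^0X,E^*(-3))=0$. So $E\otimes X$ has cohomology only in degrees $0$ and $1$. If $H^*(E\otimes F)=0$ and $F'$ is a subobject of $F$, it follows that $H^0(E\otimes F')=0$, and so $\chi(E\otimes F')\le0$.

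By Proposition \ref{strings}, there are such bundles $E_1,E_2$ with $\Delta(E_1)<\Delta<\Delta(E_2)$ whose tensor products with $G$ and $G'$ are acyclic. By semicontinuity from $G^{\oplus k}$, the same holds for the general member of $\fN_k$. Let $F$ be any of these sheaves. It is Gieseker stable.

The number $\chi(c\cdot F')/r$ is a strict convex combination of the two numbers $\chi(E_i\otimes F')/\rk E_i$, whose difference is a nonzero multiple of $\rk F'$. So $\chi(c\cdot F')\le0$, and equality forces $\rk F'=0$. In that case $\mathcal H^{-1}(F/F')$ is torsion free of rank zero, so $F'$ is a subsheaf of $F$ of the same slope. Hence $F'$ is $0$ or $F$.
\end{proof}

\subsection{Comparison with the moduli space of sheaves}

\begin{lemma}\label{big}
The stack $\fZ_k$ is smooth and irreducible, and the complement of $\fZ_k\cap\fN_k$ in it has codimension at least two.
\end{lemma}

\begin{proof}
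Let $F\in\fZ_k$ and $j\in\{1,2\}$. As $t_0>1$, the semicircle \eqref{wall} meets its translate by $-j$, at $s=s_0-j/2$. There $F$ and $F(-j)$ are semistable objects of the same heart, of slopes $j/2$ and $-j/2$. Hence $\Ext^i(F,F(-j))=0$ for $i\le0$. The Koszul complex
$$0\to\OO(-3)\to\OO(-2)^3\to\OO(-1)^3\to\OO\to0$$
now gives $\Hom(F,F(-3))=0$. By Serre duality,
$$\Ext^2(F,F)=0,\qquad\Ext^2(F,F(-1))=0 .$$
The first equality shows that $\fZ_k$ is smooth. The second shows that, for a fixed line $\ell$, the map $\Ext^1(F,F)\to\Ext^1_\ell(F|_\ell,F|_\ell)$ is surjective.

Skyscraper sheaves have slope $+\infty$, so $\Hom(\OO_p,F)=0$ for all $p$. The first map in \eqref{heart} is therefore injective on fibres, and $F$ is a two--term complex of bundles. Thus $F|_\ell\cong K[1]\oplus K'$, where $K$ is a bundle, $K'$ is a sheaf of the same rank $\nu$, and $\deg K'-\deg K=d$.

Let $F$ be a general point of a component of the locus where $\nu\ge1$. By generic flatness, the tangent vectors to that component induce the zero map $K\to K'$. But $\Hom(K,K')$ is a direct summand of $\Ext^1_\ell(F|_\ell,F|_\ell)$, and its dimension is at least $\chi(K,K')=\nu(\nu+d)\ge2$. So the locus has codimension at least two.

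Outside it, $F$ is a pure sheaf. It is Gieseker semistable, because its subsheaves are subobjects in $\mathcal A_{s_0}$. Irreducibility now follows from that of $\fN_k$ and Lemma \ref{stable}.
\end{proof}

\begin{proposition}\label{model}
The variety $Z_k$ is normal and birational to $M(u_k)$. For $j\ge1$ we have $H^0(Z_k,L^j)=H^0(\fN_k,\Theta_c^j)$. In particular, $H^0(Z_k,L)=V_k$.
\end{proposition}

\begin{proof}
The first statement follows from Lemmas \ref{stable} and \ref{big}. By Lemma \ref{big}, sections on $\fN_k$ extend to $\fZ_k$.

Conversely, $\bigoplus_jH^0(Z_k,L^j)$ is integral over the ring of semi--invariants of the complexes \eqref{heart}. Let $(P_1',P_2',P_3')$ be the standard triple twisted by $\OO(1-m)$. By \eqref{signs},
$$jc=b_1[P_1']-b_2[P_2']-b_3[P_3'],\qquad b_1,b_2,b_3\ge0 .$$
By Theorem \ref{DW}$(a)$, the semi--invariants of degree $j$ are spanned by the determinants of $R\Gamma(F\otimes\psi)$, for general
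$$\psi:(P_1')^{b_1}\to(P_2')^{b_2}\oplus(P_3')^{b_3}.$$
Such a map drops rank in codimension $jr+1\ge3$. So it is surjective, and its kernel is a bundle $E$ of class $jc$. The determinant is $\theta(E,\cdot\,)$, which is regular on $\fN_k$. As $\fN_k$ is smooth, every section of $L^j$ is regular on it too.
\end{proof}

\section{Direct sums as log canonical centers and the descent in the degree}\label{s:lc}

\subsection{A volume form with logarithmic poles}
A sheaf $F\in\fN_k$ is the cokernel of a map of bundles of equal rank. The determinant of that map is a form $f=\sum_{\mathbf m}f_{\mathbf m}x^{\mathbf m}$ of degree $d$. The coefficients $f_{\mathbf m}$ are sections of $\mathsf H=\det(\mathcal F|^{\mathbf L}_p)$, where $\mathcal F$ is the universal sheaf and $p$ is a point. Of the exponents $\mathbf m$, there are $3d$ on the boundary of the Newton triangle and $g=\binom{d-1}2$ in its interior.

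Write $[\mathcal F]=\sum_i\xi_i\boxtimes v_i$ with $\xi_i\in K(\fN_k)$ and $v_i\in K(\PP)$. Since $\chi(u_k,v)-\chi(v,u_k)=-3d\rk v$, the canonical bundle of $\fN_k$ is
$$\det R\Hom(\mathcal F,\mathcal F)=\bigotimes_i(\det\xi_i)^{-3d\rk v_i}=\mathsf H^{-3d}.$$
Let $\mathsf S_k$ be the smooth algebraic space of simple semistable sheaves of class $u_k$. It has dimension $d^2+1$ and contains the stable locus of $M(u_k)$. We obtain a rational top form $\omega_k$ on $\mathsf S_k$ with
\begin{equation}\label{divisor}
\operatorname{div}\omega_k=-\sum_{\mathbf m\text{ on the boundary}}\operatorname{div}f_{\mathbf m}.
\end{equation}

\begin{proposition}\label{logpoles}
The form $\omega_k$ has logarithmic poles, and it vanishes along no prime divisor of $Z_k$.
\end{proposition}

\begin{proof}
The first part is the classical separation of variables for a family of Jacobians. Let $U\subset|\OO(d)|$ be the set of smooth curves. Over $U$, the space $M(u_k)$ is a relative Picard variety. Put $\operatorname{dlog}=dx\,dy/xy$ in affine coordinates. The forms $\eta_{\mathbf m}=\operatorname{Res}(x^{\mathbf m}f^{-1}\operatorname{dlog})$, for interior $\mathbf m$, are a basis of the holomorphic forms on the curve $f=0$.

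Normalize one boundary coefficient to be $1$. Let $\omega_\partial$ be the wedge of the forms $df_{\mathbf m}/f_{\mathbf m}$ for the other boundary coefficients. The form
$$\bigwedge_{\rm interior}\eta_{\mathbf m}\wedge\bigwedge_{\rm interior}df_{\mathbf m}\wedge\omega_\partial$$
has the divisor \eqref{divisor} over $U$. Its ratio with $\omega_k$ is thus a unit on $U$. This unit is constant, because the discriminant hypersurface is irreducible (or empty, if $d=1$).

Now choose $g$ points $z_i$ on the curve, and one point $z$ of its intersection with a fixed line. Pull back along the generically finite map
$$(f,z_1,\dots,z_g,z)\mapsto\OO\big(z_1+\dots+z_g+(\chi(u_k)-1)z\big).$$
The factor $\bigwedge\eta_{\mathbf m}$ becomes $\det(\eta_{\mathbf m}(z_i))$. So, up to a constant, $\omega_k$ becomes the residue along $f(z_1)=\dots=f(z_g)=0$ of
$$\det(z_i^{\mathbf m})\ \bigwedge_i\frac{\operatorname{dlog}z_i}{f(z_i)}\wedge\bigwedge_{\rm interior}df_{\mathbf m}\wedge\omega_\partial .$$
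The $g$ equations are linear in the interior coefficients, with Jacobian $\det(z_i^{\mathbf m})$. The residue is therefore $\pm\bigwedge_i\operatorname{dlog}z_i\wedge\omega_\partial$. This is the pullback of the invariant form on a torus of dimension $2g+3d-1$ under a generically finite map. So $\omega_k$ has logarithmic poles.

For the second part, let $D$ be a prime divisor of $Z_k$. If $d\le2$, then $Z_k=|\OO(d)|$ by Proposition \ref{model}, and $\omega_k$ is a multiple of $\omega_\partial$, which has no zeros. Let $d\ge3$, and take a prime divisor of $\fZ_k$ dominating $D$. By Lemmas \ref{big} and \ref{unstable}, its general point is a Gieseker stable sheaf. So $D$ is the birational transform of a prime divisor of $\mathsf S_k$, and \eqref{divisor} gives $\ord_D\omega_k\le0$.
\end{proof}

\subsection{The loci of direct sums}
Define $\iota,\iota':Z_k\to Z_{k+1}$ by $\iota(F)=F\oplus G$ and $\iota'(F)=F\oplus G'$. These morphisms commute, and they are injective by the Jordan--H\"older theorem. After trivializing $\Theta_c$ at $G$ and $G'$, both pull $L$ back to $L$.

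\begin{proposition}\label{center}
For $k\ge1$, the images $\iota(Z_k)$ and $\iota'(Z_k)$ are lc centers of $Z_{k+1}$ for the form $\omega_{k+1}$.
\end{proposition}

\begin{proof}
We treat $\iota$. Let $F\in\fN_k$ be general, of degree $d=ke$. Then $F$ is stable and $F\not\cong G$, so $\dim\Ext^1(G,F)=de$. A nonsplit extension
$$0\to F\to\widetilde F\to G\to0$$
is simple, semistable and $c$--semistable. It determines $F$, and it determines the extension class up to a scalar. Let $\Sigma\subset\mathsf S_{k+1}$ be the closure of the set of these extensions. It is irreducible, and
$$\operatorname{codim}\Sigma=\big((d+e)^2+1\big)-(d^2+1)-(de-1)=de+e^2+1 .$$
The image of $\widetilde F$ in $Z_{k+1}$ is $F\oplus G$. So the valuation $v$ obtained by blowing up the generic point of $\Sigma$ has center $\iota(Z_k)$.

If a square matrix has corank at least $\nu$ along $\Sigma$, then its determinant has multiplicity at least $\nu$ along $\Sigma$. Since $\widetilde F$ surjects onto $G$, we get
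$$v(f(p))\ge\dim G\otimes\CC(p)\qquad\text{for every }p\in\PP .$$
The three corner coefficients of $f$ are its values at the vertices of $T$. Each side carries $d+e-1$ further coefficients, and these are linear combinations of values of $f$ on that side. By \eqref{counts},
$$\sum_{\mathbf m\text{ on the boundary}}v(f_{\mathbf m})\ \ge\ (d+e-1)e+(e+1)=de+e^2+1 .$$
By \eqref{divisor}, $\ord_v\omega_{k+1}=\operatorname{codim}\Sigma-1-\sum v(f_{\mathbf m})\le-1$. Equality holds by Proposition \ref{logpoles}.
\end{proof}

\begin{example}
Let $\mu=0$ and $k=1$. Then $Z_2$ is the space $\PP^5$ of conics, and $\omega_2$ is its toric form. The image $\iota(Z_1)$ is the plane of conics containing one side of $T$. It is the intersection of three coordinate hyperplanes.
\end{example}

\begin{corollary}\label{exact}
For $k\ge0$, the map $\iota^*:V_{k+1}\to V_k$ is surjective, and the sequence
$$V_{k+2}\xrightarrow{\ (\iota^*,\,\iota'^*)\ }V_{k+1}\oplus V_{k+1}\xrightarrow{\ (s,s')\,\mapsto\,\iota'^*s-\iota^*s'\ }V_k$$
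is exact.
\end{corollary}

\begin{proof}
We identify $V_k$ with $H^0(Z_k,L)$. For $k=0$, surjectivity holds because $\theta(E,G)\ne0$ for some $E$. For $k\ge1$, the morphism $Z_k\to\iota(Z_k)$ is finite and bijective. By Proposition \ref{center} and Theorem \ref{AF}, a section on $Z_k$ descends to $\iota(Z_k)$ and extends to $Z_{k+1}$.

Let $W=\iota(Z_{k+1})$ and $W'=\iota'(Z_{k+1})$, both in $Z_{k+2}$. The objects $G$ and $G'$ are $c$--stable and not isomorphic. So a direct sum of stable objects which contains both has the form $F\oplus G\oplus G'$. That is, $W\cap W'=\iota\iota'(Z_k)$ as sets. If $\iota'^*s=\iota^*s'$, then $(s,s')$ is constant on the fibres of $Z_{k+1}\sqcup Z_{k+1}\to W\cup W'$. By Theorem \ref{AF}, it descends to $W\cup W'$ and extends to $Z_{k+2}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Rank one and extremal classes are treated in Appendix \ref{a:extremal}, so we keep the hypotheses of this section. Let $\sigma,\sigma':V_k^*\to V_{k+1}^*$ be the transposes of $\iota^*,\iota'^*$. Since $\theta_{F\oplus G}=\theta_F\theta_G$,
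$$\SD_{k+1}(\sigma x)=\theta_G\,\SD_k(x),\qquad \SD_{k+1}(\sigma'x)=\theta_{G'}\,\SD_k(x).$$
By Corollary \ref{exact}, $\sigma$ is injective. Moreover, if $x,y\in V_{k+1}^*$ satisfy $\sigma x=\sigma'y$, then $x=\sigma'z$ for some $z\in V_k^*$.

We use descending induction on $k$, starting from Corollary \ref{large}. Assume that $\SD_{k+1}$ and $\SD_{k+2}$ are bijective.

If $\SD_k(z)=0$, then $\SD_{k+1}(\sigma z)=0$. So $\sigma z=0$ and $z=0$.

Let $b\in B_k$, and write $\theta_{G'}b=\SD_{k+1}(x)$ and $\theta_Gb=\SD_{k+1}(y)$. Then $\SD_{k+2}(\sigma x)=\SD_{k+2}(\sigma'y)$, so $\sigma x=\sigma'y$. Hence $x=\sigma'z$, and $\theta_{G'}b=\theta_{G'}\SD_k(z)$. Since $\fM$ is smooth and irreducible and $\theta_{G'}\ne0$, we conclude that $b=\SD_k(z)$. \qed

\appendix
\section{Rank one and extremal classes}\label{a:extremal}

The arguments here follow known lines \cite{Yuan12,Abe15,Yuan21}. We include them so that Theorem \ref{main} has no exceptions.

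\subsection{Rank one}
Here $\mu=0$, and $M(c)$ is the Hilbert scheme of $n$ points. The bundle $\Theta_{u_k}$ comes from the symmetric product, so $B_k=\operatorname{Sym}^nH^0(\OO(d))$. Also $\Theta_c=\Theta_\OO\otimes\mathsf H^n$, and
$$\theta(I_Z,F)=\theta(\OO,F)\prod_{z\in Z}f(z).$$
Let $s\in V_k$. Over a smooth curve, $\Theta_\OO$ is a principal polarization. So $s/\theta(\OO,\cdot\,)$ is the pullback of a rational section of $\OO(n)$ on $|\OO(d)|$. Every plane curve has a linear determinantal equation \cite{Bea}, that is, it supports a sheaf $F$ with $\theta(\OO,F)\ne0$. So this rational section has no poles. Hence $V_k=\theta(\OO,\cdot\,)\operatorname{Sym}^nH^0(\OO(d))^*$, and $\theta$ is the tautological perfect pairing.

\subsection{Extremal classes of rank at least two}
We use the exceptional triples of \cite{CHW}. There is an exceptional triple $(E_\alpha,E_\gamma,E_\beta)$ with $\alpha<\mu<\beta$. It is $(\OO(-1),\OO,\OO(1))$ if $\gamma=0$, and it satisfies $\beta-\alpha\le1$ otherwise \cite{DLP,Dre}. Put
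$$(P_1,P_2,P_3)=\begin{cases}(E_\alpha^*(-3),\,E_\beta^*,\,E_\gamma^*)&\text{if }\mu\le\gamma,\\[2pt]
(E_\gamma^*(-3),\,E_\alpha^*(-3),\,E_\beta^*)&\text{if }\mu>\gamma.\end{cases}$$

Exceptional bundles with $\mu(P)\le\mu(P')$ have $\Ext^{>0}(P,P')=0$ \cite{Dre}. So $\mathcal Hom(P,P')$ is $0$--regular, hence globally generated, when $\mu(P')-\mu(P)\ge2$. For $\gamma=0$ the $P_i$ are consecutive line bundles. In all cases, then, $\mathcal Hom(P_1,P_2\oplus P_3)$ is globally generated if $\mu\le\gamma$, and $\mathcal Hom(P_1\oplus P_2,P_3)$ is globally generated if $\mu>\gamma$.

Write $u_k=\sum w_i[P_i]$. Then $w_1=\chi(P_1^*(-3)\cdot u_k)$ and $w_3=\chi(P_3^*\cdot u_k)$. By \eqref{RR}, $w_1<0\le w_3$, and $w_3=0$ only if $\mu=\gamma$.

\medskip
\emph{Case 1: $c$ is a multiple of $[E_\gamma]$.} Then $B_k=\CC$ and $\theta\ne0$, so we need $\dim V_k\le1$. Here $w_3=0$ and $w_2>0$. Take the minimal format. Since $H^*(E_\gamma\otimes P_i)=0$ for $i=1,2$, the cokernel $F$ of any injective $\phi\in H$ has $H^*(E_\gamma\otimes F)=0$, and so it is semistable. By Lemma \ref{extend}$(a)$, $V_k$ embeds in the polynomials on $H$. The same vanishing shows that these polynomials are invariant under scaling of $\phi$. So they are constant.

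\medskip
\emph{Case 2: $\mu\ne\gamma$ and $\Delta=\delta(\mu)$.} The slopes $0$ and $\pm\frac12$ are exceptional, so $d\ge3$. For $E\in\fM$, semistability gives $H^0(E\otimes P_i)=H^2(E\otimes P_i)=0$. Thus $E$ corresponds to the module $X$ with $X_i=H^1(E\otimes P_i)$.

By \eqref{RR}, $X_o=0$, where $o=3$ if $\mu<\gamma$ and $o=1$ if $\mu>\gamma$. The other two spaces are nonzero, because $c$ is not a multiple of an exceptional class. So $\fM$ is a dense open substack of $[\Rep(Q',\mathbf n)/GL_{\mathbf n}]$, where $Q'$ is the Kronecker quiver on the other two vertices. The relation $\sum w_in_i=0$ gives $w_2>0$ if $\mu<\gamma$, and $w_2<0$ if $\mu>\gamma$. Hence Lemma \ref{extend}$(b)$ applies.

Take a format which is minimal at $o$ and large at the other vertices. A section $s\in V_k$ gives a polynomial on $H$. Since $n_o=0$, it is invariant under scaling the rows or columns labelled $o$, so it does not involve them. It is therefore an $\mathbf n$--semi--invariant for $Q'$. By Theorem \ref{DW}$(b)$, it is a linear combination of functions $\theta_\phi(X)$, where $X$ may be taken in the dense open set $\fM$. So $V_k$ is spanned by theta functions, and $\SD_k$ is injective.

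Finally, $\theta_F$ is a polynomial on $\Rep(Q',\mathbf n)$ for general $F$, in every degree, and these $\theta_F$ span all theta functions. By Lemma \ref{integral}, every element of $B_k$ is integral over them, so it is a polynomial too. By Theorem \ref{DW}$(a)$, it is a linear combination of functions $\theta_\phi$ with $\phi$ general, that is, of theta functions. So $\SD_k$ is surjective. \qed

\end{document}
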